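# Approximating Sequence Alignment to Within 1 + n^(−δ) in Strongly Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a shortest monotone path in an n × n grid with arbitrary edge costs in [0,1] can be found, up to additive error O(n^(1−δ)), in randomized time O(n^(2−δ)), for an absolute constant δ > 0. This gives the first strongly subquadratic approximation schemes for geometric edit distance, metric-weighted edit distance, longest common subsequence over any alphabet, and dynamic time warping over metrics of small polynomial spread. Nothing is assumed about the shape of the sequences, and the relative error is polynomially small.

## 1. Introduction

Dynamic time warping (DTW), edit distance and longest common subsequence (LCS) have no exact strongly subquadratic algorithms unless SETH fails [ABW, BI, BK]. Agarwal, Fox, Pan and Ying [AFPY] gave subquadratic (1+ε)-approximations for DTW and geometric edit distance on packed, bounded and backbone sequences. We consider arbitrary sequences.

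### Previous results

- **DTW.** Kuszmaul [K] gave an $O(n^\alpha)$-approximation in time $\tilde O(n^{2-\alpha})$ for well-separated tree metrics. No $n^{o(1)}$-approximation in strongly subquadratic time was known, even on three symbols. Wang [W] rules out deterministic ones under the Gap Block Disjointness hypothesis.
- **Geometric and metric-weighted edit distance.** After the polynomial factors of [K, FL], factor $3+\varepsilon$ was reached in strongly subquadratic time [MTW, DKK]. Gorbachev [G] reached factor 3, and asked whether a $(1+\varepsilon)$-approximation for arbitrary metrics can save even a polylogarithmic factor.
- **LCS.** Mao and Rubinstein [MR] gave an approximation scheme running in time $n^2/2^{\log^{\Omega(1)}n}$, and one for unit-cost edit distance.
- **Unit-cost edit distance.** A recent preprint [O] gives time $n^{1+o(1)}$ for every fixed $\varepsilon$. In that case it is much faster than our algorithm.

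### New results

The *alignment grid* has vertex set $\{0,\dots,m\}\times\{0,\dots,n\}$, where $m\le n$, and edges in directions $(1,0)$, $(0,1)$ and $(1,1)$. Evaluating a cost and performing an arithmetic operation take unit time.

**Theorem 1.** There are an absolute constant $\delta>0$ and a randomized $O(n^{2-\delta})$-time algorithm that, for arbitrary edge costs in $[0,1]$, returns with high probability a path from $(0,0)$ to $(m,n)$ of cost at most $\mathrm{OPT}+O(n^{1-\delta})$.

**Corollary 2.** There is an absolute constant $\delta'>0$ such that, for sequences of length at most $n$, each of the following can be approximated within a factor $1+O(n^{-\delta'})$, with high probability, in time $O(n^{2-\delta'})$:

- (a) edit distance with a uniform gap penalty and arbitrary nonnegative substitution costs, which includes the edit distance of [AFPY] for all point sequences;
- (b) LCS over any alphabet;
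- (c) DTW over any metric, if the spread of the input (largest distance divided by smallest nonzero distance) is at most $n^{\delta'}$;
- (d) weighted edit distance for any metric on the alphabet together with the gap symbol.

The constant $\delta$ is very small, and the algorithm is not practical. For DTW with unrestricted spread we obtain only additive error $O(n^{1-\delta})$ times the diameter. The multiplicative problem in that case remains open.

### Method

Section 3 proves a query lemma. On a problem of length $b$, it improves a known estimate by any constant factor while inspecting only a $(\log b)^{-a}$ fraction of the subproblems, for any constant $a$. Section 4 decomposes all nearly shortest paths into subproblems, with overhead polylogarithmic in $b$. Section 5 fixes $b$ to be a large constant and recurses. Each level of the recursion then saves a constant factor, which gives a polynomial saving overall.

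The evenness estimate in §3.1 is a form of the "tree total deviation" bound of [MR]. Using many coarse estimates and few fine ones is in the spirit of precision sampling [AKO] and multilevel Monte Carlo [Gi]. Exploiting the near-linearity of a potential at most scales was suggested by Cheeger's differentiation theory [C].

Logarithms are to base 2, and $x_+=\max(x,0)$.

## 2. Monge systems

A *Monge system* has linearly ordered columns $V_0,\dots,V_\ell$ with $N$ points in total. Between consecutive columns it has costs $A(x,y)\in\mathbb R\cup\{\infty\}$ satisfying
$$A(x,y)+A(x',y')\le A(x,y')+A(x',y)\qquad(x\le x',\ y\le y').$$
Let $d$ be the shortest-path distance. Uncrossing two paths shows that $d$ satisfies the same inequality between any two columns. Deleting points leaves a Monge system.

The algorithm is given costs $\tilde A$ with $A\le\tilde A\le A+1$. A *query* at a point $x$ reveals $A(x,\cdot)$. Put
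$$Q(N,\ell,\varepsilon)=N^{1+\gamma}\ell^{-3\gamma}\varepsilon^{-p}.$$

**Theorem 3.** There are absolute constants $\gamma,p>0$ with the following property. If $V_0$ and $V_\ell$ are single points at distance $d$, then one can compute $X$ such that $d\le X\le d+\varepsilon\ell$ with probability at least $2/3$, using $O(Q(N,\ell,\varepsilon))$ queries and $\mathrm{poly}(N)$ time.

Sections 3–5 prove Theorem 3. Sections 6 and 7 deduce Theorem 1 and Corollary 2.

## 3. The screening lemma

A *screening instance* of integer length $b$ consists of the following known data.

- **Columns.** The time interval $[0,b]$ is cut into equal steps, a whole number of them per unit interval. Each step boundary carries a linearly ordered column of vertices. The *width* is the number of vertices divided by the number of steps.
- **Items.** An item $\tau$ has a positive price $a_\tau$. It spans consecutive steps within one unit interval, of total duration $|\tau|$, and specifies a vertex in each column of its span.
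- **Routes.** There are finitely many routes. A route $P$ has a vertex $P_t$ in each column. It uses a set of items with nonoverlapping spans and passes through their vertices. It has numbers $u\ge0$ on its steps, of total at most $b$. For each unit interval $[j-1,j]$ it has a number $k_j(P)$, which is at most the total of $u$ there.
- **Worlds.** There are finitely many worlds. A world specifies gains $g_\tau\in[0,|\tau|]$, Monge costs $A\ge0$ between consecutive columns, and a real potential $\psi$ with $\psi(y)-\psi(x)\le A(x,y)$. Along every route, $A\le u$ and
$$c_j(P):=k_j(P)-\sum_{\tau\text{ used by }P\text{ in }[j-1,j]}g_\tau\ \ge\ \big(\psi(P_j)-\psi(P_{j-1})\big)_+ .$$

The true world is unknown. Paying $a_\tau$ reveals $g_\tau$. Write $\Delta\psi$ for increments of $\psi$ along a route, and set
$$\mathrm{val}=\min_P\sum_jc_j(P),\qquad \mathrm{low}=\min_P\big(\psi(P_b)-\psi(P_0)\big)\le \mathrm{val}.$$

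**Lemma 4.** Fix $a\ge0$, $C\ge1$ and $\varepsilon>0$. For all large $b$, every instance of width at most $b^C$ has a randomized strategy with the following properties in every world. Its expected payment is at most $(\log b)^{-a}$ times the total price. With probability at least $9/10$, it outputs $X$ with $\mathrm{low}-\varepsilon b\le X\le\mathrm{val}+\varepsilon b$.

Let $\mathcal A(a,C)$ be this statement for all $\varepsilon$. Querying everything proves $\mathcal A(0,C)$. We will show
$$\mathcal A(a,C+2)\ \Longrightarrow\ \mathcal A\big(a+\tfrac1{10^4C},\,C\big).\tag{1}$$
The lemma follows because $\sum_i1/(C+2i)$ diverges.

In this section, $o(1)$ refers to $b\to\infty$. The constants in $O(\varepsilon)$, $O(\sqrt\varepsilon)$, $O(\varepsilon h)$ and $O(1/K)$ are absolute. Other constants may depend on $a$, $C$ and $\varepsilon$.

### 3.1 Setup

Assume that $\varepsilon$ is small, and normalize the total price to 1. In any world with $\mathrm{low}<0$, replace $\psi$ by 0, which only strengthens the claim. Then $0\le\mathrm{low}\le\mathrm{val}\le b$. Put
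$$J=\log b,\quad W=b^C,\quad \theta=J^{-1/40},\quad R=\lceil5C\ln(1/\varepsilon)\rceil,\quad \sigma=\lceil R/\varepsilon\rceil,\quad K=R\sigma/\varepsilon .$$
Let $S$ be a power of two with $S=\Theta(J^{1/(4000C)})$.

It suffices to give, for every prior distribution on worlds, a strategy with expected payment at most $S^{-1/2}J^{-a}$ and
$$\mathbb E\big[(\mathrm{low}-X)_++(X-\mathrm{val})_+\big]=O(\sqrt\varepsilon)\,b.\tag{2}$$
Indeed, the minimax theorem, applied to the sum of the two normalized quantities, gives one strategy that satisfies both bounds in every world, up to an absolute factor. Markov's inequality then gives (1), since $\varepsilon$ is arbitrary.

Let $D$ be the true world, and let $P$ be a fixed optimal route of $D$. The strategy works in rounds. Sections 3.1–3.4 describe one round, which starts from the current posterior $\nu$. Within the round, "route" means a possible value of $P$ under $\nu$.

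**Lanes.** In each column, partition $[0,1)$, in order, into one interval per vertex $x$, of length $\nu(P\text{ visits }x)$. For $\xi\in[0,1)$, *lane* $\xi$ visits in each column the vertex whose interval contains $\xi$.

For Monge costs, the monotone coupling is the cheapest coupling of two marginals. So in every world, a uniformly random lane has expected total $A$-cost at most $b$. Its expected total $\Delta\psi$ is at least $\mathrm{low}\ge0$. Since $|\Delta\psi|\le2A-\Delta\psi$ on each step, its expected total of $A+|\Delta\psi|$ is at most $3b$.

Call a lane *steep* at an integer time $s$ if the mean of $A+|\Delta\psi|$ per unit time exceeds $K$ on some interval $[s-x,s+x]$, with $x$ a positive integer. Let $\mathcal S_s\subseteq[0,1)$ be the set of steep lanes. By the Hardy–Littlewood maximal inequality, the average of $|\mathcal S_s|$ over $s$ is $O(1/K)$ in every world.

The *range* of a route over a time interval is the smallest interval containing the intervals of its vertices there. Let $o_t(x)$ be the length of its range over $[t-x,t+x]\cap[0,b]$. For an interval $G$, write $\lambda G$ for its concentric dilation by the factor $\lambda$.

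**Scales.** Shift the dyadic time grid by a uniformly random integer modulo $2^{\lfloor J\rfloor}$. Choose $R$ independent scales $L=2^j$, with $j$ a uniform integer in $[J/2,J]$. At each chosen scale we use three kinds of dyadic interval:

- *blocks*, of length $L$;
- *strips*, of length $h=L/S$;
- *ticks*, of length $\Theta(LJ^{-1/20})$.

Ignore blocks not contained in $[0,b]$. They cover an expected $o(1)$ fraction of the time.

Let $h_1$ be the largest power of two that is at most $\varepsilon h/(10K)$. The first and last $2h_1$ time units of a strip $I$ are its two *windows*, and the remainder is $I^\circ$.

A *random time* $t$ is the left column of a uniformly random step. Because of the shift, each window center of the strip containing $t$ takes any given integer value with probability at most $1/b$, at every scale.

**Evenness.** A nonnegative function on steps is *even* on a block if its mean per unit time on every tick is within $\varepsilon$ of its mean on the block.

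If the function has total at most $b$ and is independent of the scale, then it is uneven on the block of a random time with probability at most $J^{-1/4}$. To see this, extend it by zero and consider the martingale of its dyadic means. The martingale exceeds $J^{1/3}$ with probability $O(J^{-1/3})$. Stopped at that point, it is bounded by $2J^{1/3}$, so its expected squared increments sum to $O(J^{2/3})$. Hence, at a random scale, the tick mean and the block mean differ by more than $\varepsilon$ with probability $O(J^{-1/3}\log J)$. Now multiply by the $O(J^{1/20})$ ticks in a block.

### 3.2 Gates

A route is *calm* on a block if both of the following hold:

- $u$ is even on the block, with mean at most $K$;
- with probability at least $1-\theta$ over a world drawn from $\nu$, the function $u-\Delta\psi$ along the route is even on the block, with mean at most $J^{1/30}$.

The function $u-\Delta\psi$ is nonnegative and has total at most $b$. By the evenness estimate and Markov's inequality, $P$ is therefore calm on the block of a random time with probability at least $1-1/K-o(1)$.

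A calm route has total $u$ at most $\varepsilon h$ on each window. Also, with probability at least $1-\theta$, the potential varies along it by $o(h)$ on every tick.

Fix a window $w$ with center $s$. A dyadic interval $G\subseteq[0,1)$ is *swept* if $3G$ lies in the range of some calm route over some tick of $w$. For each swept $G$, fix such a witness route and tick.

Give each calm route a *gate* as follows. Let $\rho$ be its range over $w$.

- **Type I.** If a maximal swept interval of length at least $|\rho|$ meets $\rho$, choose one such interval $G$. Then $\rho\subseteq3G$.
- **Type II.** Otherwise, choose a dyadic interval $G\subseteq\rho$ with $|G|\ge|\rho|/4$.

The type is regarded as part of the gate.

**Claim 1.** The distinct gates of a window have total length $O(\log J)$.

*Proof.* Type I gates are disjoint. Consider a type II gate $G\subseteq\rho$. The route's tick ranges, of which there are at most $J$, cover $\rho$. Let $z$ be a power of two in $(|\rho|/(64J),\,|\rho|/(32J)]$. Apart from length $2z$ at each end, every tick range is covered by swept intervals of length $z$. The omitted length is at most $|\rho|/8\le|G|/2$.

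Thus half of $G$ is covered by maximal swept intervals with lengths in $[|G|/(64J),\,4|G|]$. Maximal swept intervals are disjoint, as are type II gates of any one length. Each maximal swept interval is charged by only $O(\log J)$ gate lengths. ∎

In a given world, a type I gate is *valid* if $\psi$ varies by at most $\varepsilon h$ along its witness on the witness tick. Its *value* is then the potential of the witness at the start of that tick. A type II gate is *valid* if it contains a lane outside $\mathcal S_s$. Its value is then the potential at time $s$ on one such lane.

**Claim 2.** Suppose that a calm route $Z$ has valid gates, with values $v_1$ and $v_2$, in the two windows of a strip $I$. Then
$$\Delta\psi(Z,I)-O(\varepsilon h)\ \le\ v_2-v_1\ \le\ \Delta\psi(Z,I^\circ)+O(\varepsilon h).\tag{3}$$

*Proof.* Consider one window, whose gate has value $v$, and let $Z'$ be the witness or lane defining $v$. By containment of ranges, $Z$ is weakly below $Z'$ at one time and weakly above it at another. For type I, both times lie in the witness tick. So some step $t\to t^+$ between these times weakly reverses the order of $Z$ and $Z'$.

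By the Monge inequality, $A(Z_t,Z'_{t^+})$ and $A(Z'_t,Z_{t^+})$ are at most $2\varepsilon h$. Since $\Delta\psi\le A$, the potential of $Z$ is at least $v-O(\varepsilon h)$ at the start of the window, and at most $v+O(\varepsilon h)$ at its end. Apply this to both windows. ∎

For a route with gate $G$, its *enlarged gate* is the smallest $2^kG$, with $k\ge0$, that contains its range over $[s-L,s+L]$.

### 3.3 Good routes

Call a vertex in a strip $I$ *crowded* if, for one of the two windows, its interval lies in $10S^{1/10}G$ for more than $S^{1/8}$ gates $G$. Partition $[0,\infty)$ into *bins* of length $L^{C+1}/W$.

A route is *good* on $I$ if the following hold, where $s$ ranges over both window centers.

1. It is calm on the block of $I$.
2. $o_s(2h)\le S^{1/10}o_s(h_1)$.
3. $o_s(L)\le S^{10C}o_s(2h)$ and $o_s(L)\le L^{C+1}/W$.
4. For each of its type II gates $G$, the following event has $\nu$-probability at most $\theta$: we have $G\subseteq\mathcal S_s$, but $\mathcal S_s$ has density less than $1/128$ in the enlarged gate.
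5. It spends time at most $\varepsilon h$ on crowded vertices of $I$.
6. Its *bin pair*, consisting of the bin that contains the bottom of its range over $I$ and the next bin, contains on average at most $(h/2)^{C+2}$ vertex intervals per step of $I^\circ$.

By condition 3, the bin pair contains the whole range over $I$.

In every block, sample $\sigma$ strips independently and uniformly.

**Claim 3.** For a random time $t$, with probability $1-O(\varepsilon)$ there is a chosen scale at which $P$ is good on the strip of $t$, $P$ is good on a sampled strip of the same block, and the true cost $c(P)$ is even on that block.

*Proof.* We first bound the failure probability, at one random scale, of each requirement other than condition 3. Condition 1 and the evenness of $c(P)$ fail with probability at most $1/K+o(1)$.

*Condition 2.* The entropy of $P_t$ is at most the logarithm of the size of its column. Hence $\mathbb E\log(1/o_s(1))=O(J)$. The ratio $h/h_1$ is constant and $o_s$ is nondecreasing. Telescoping over scales gives $\mathbb E\log(o_s(2h)/o_s(h_1))=O(1)$. So the failure probability is $O(1/\log S)=o(1)$.

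*Condition 4.* Fix $s$ and a world independent of $P$. Call an interval *dense* if $\mathcal S_s$ has density at least $1/4$ in it, and *sparse* if the density is below $1/32$. For a type II gate, the range over $[s-L,s+L]$ occupies at least a quarter of the enlarged gate. So the event in condition 4 makes this range sparse and the window range dense.

Consider decreasing sequences of ranges that alternate sparse, dense, sparse, and so on. Let $U_i$ be the union of all ranges that occur as the $i$-th sparse term of such a sequence, and let $U'_i$ be the same for dense terms. Every finite family of intervals has a subfamily with the same union and overlap at most two. Therefore
$$|U_{i+1}|\le|U_i'|\le8|\mathcal S_s\cap U_i|\le|U_i|/2.$$
A uniform point in the interval of $P_s$ is uniform in $[0,1)$, and it lies in all ranges of $P$ around $s$. The expected number of alternations among these ranges is thus $O(1)$. So the event occurs at $O(\log(L/h_1))=O(\log J)$ scales in expectation. By Markov's inequality, condition 4 fails with probability $O(\log J/(J\theta))=o(1)$.

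*Condition 5.* By Claim 1, the crowded vertices of each column have total length $O(S^{1/10-1/8}\log J)=o(1)$. Apply Markov's inequality.

*Condition 6, when condition 3 holds.* Each bin pair occurs with probability at most $2L^{C+1}/W$, and each vertex interval lies in at most two bin pairs. Averaged over strips, the expected number of vertices per step in the bin pair of $P$ is $O(L^{C+1})=o(h^{C+2})$. Apply Markov's inequality.

Summed over the $R$ scales, these failure probabilities are $O(\varepsilon)$.

*Condition 3.* It suffices to have
$$o_t(2L)\le S^{10C}o_t(h),\qquad o_t(2L)\le L^{C+1}/W.\tag{4}$$
Except with probability $1/J$, the interval of $P_t$ has length at least $1/(WJ)$. In that case the nondecreasing function $\chi(j)=\log(Wo_t(2^j))$ takes values in $[-\log J,CJ]$.

Starting from $j=J$, descend in steps of $J/(4C)$ for as long as the next step would lower $\chi$ by more than $J$. After $i\le C$ steps, we stop at some $j^*\ge3J/4$ with $\chi(j^*)\le(C-i)J\le Cj^*$.

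On the interval $[j^*-J/(4C),\,j^*]$, the function $\chi$ increases by at most $J$, and $\chi(j^*)\le(C+1)j$. The average of $\chi(j+1)-\chi(j-\log S)$ over the integers of this interval, away from its ends, is at most $(4C+o(1))\log S$. By Markov's inequality, at least half of these integers satisfy (4). Thus a random scale satisfies (4) with probability at least $1/(5C)$, and one of the $R$ scales does so with probability at least $1-\varepsilon$.

Finally, suppose that $P$ is good on a fraction $x$ of the strips of a block. The probability that the strip of $t$ is good while no sampled strip is good equals $x(1-x)^\sigma\le1/\sigma$. Over all scales this contributes at most $R/\sigma\le\varepsilon$. ∎

### 3.4 The queries and what they certify

For each sampled strip $I'$, group its good routes into *classes* according to their two gates and their bin pair.

For each class, form a screening instance on $I'^\circ$ from the routes of the class and their vertices. Delete the items whose vertices are all crowded, leaving the numbers $k_j$ unchanged. This raises the cost of each route by at most $\varepsilon h$.

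After dividing costs and potentials by $K+1$, we may apply $\mathcal A(a,C+2)$ with accuracy $\varepsilon/(K+1)$. Take the median of $O(\log J)$ runs. In every world, with probability at least $1-\theta$, the result satisfies, in the original units,
$$\mathrm{low}_{\rm class}-\varepsilon h\le X_{\rm class}\le\mathrm{val}_{\rm class}+\varepsilon h.\tag{5}$$

By condition 2, the range of a good route over the strip lies in $10S^{1/10}G$ for both of its gates $G$. An item with an uncrowded vertex therefore belongs to $O(S^{1/4})$ classes. At each scale, the item lies in a sampled strip with probability at most $\sigma/S$. So the expected payment for these queries is
$$O(S^{-3/4}J^{-a}\log J).\tag{6}$$

Let $q=J^{-a}/S$. To finish the round, repeatedly query any unqueried item for which
$$Y_\tau:=\frac{a_\tau b}{|\tau|\Pr(P\text{ uses }\tau\mid\text{current transcript})}\le q,$$
until none is left. By the maximal inequality for nonnegative martingales, this rule ever queries $\tau$ with probability at most $q|\tau|\Pr(P\text{ uses }\tau)/(a_\tau b)$. Its expected payment over all rounds together is therefore at most $q$.

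Now draw a second world $D'$, with potential $\psi'$, independently from the posterior at the end of the round. The transcript includes all random choices. The pair ($D'$, transcript) has the same law as ($D$, transcript). Call a strip $I$ *certified* if
$$\Delta\psi'(P,I)\le c(P,I)+C'\varepsilon h,$$
where $c$ is the cost in $D$ and $C'$ is a large absolute constant.

**Claim 4.** There are sets $E_t\subseteq[0,1)$, determined by $D'$ and the transcript, such that for a random time $t$:

- $\mathbb E|E_t|=O(\varepsilon)$;
- with probability $1-O(\varepsilon)$, either $t$ lies in a certified strip or the interval of $P_t$ is contained in $E_t$.

*Proof.* Fix a chosen scale, the strip $I$ of $t$, and a sampled strip $I'$ in the same block. For a route that is good on both strips, its *signature* consists of its four gates, its four enlarged gates, and its bin pair on $I'$.

Evaluate all gates in $D'$. Write $v_1,v_2$ for the values on $I$ and $v_1',v_2'$ for those on $I'$. A signature is *spoiled* if one of the following happens:

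- (i) a type I gate is invalid, or the event in condition 4 occurs for a type II gate;
- (ii) all four gates are valid, but $v_2-v_1>(v_2'-v_1')_++C''\varepsilon h$, where $C''$ is a large absolute constant;
- (iii) inequality (5) fails in $D'$ for its class on $I'$.

Each signature is spoiled with probability $O(\theta)$. For (i) and (iii), this follows from the definitions. For (ii), fix a route with that signature. By calmness, with probability at least $1-\theta$ there is a number $\beta$ such that $\psi'$ changes along the route by $\beta x\pm2\varepsilon x$ over any union of ticks of total length $x$. Then (3) gives
$$v_2-v_1\le\beta|I^\circ|+O(\varepsilon h),\qquad v_2'-v_1'\ge\beta h-O(\varepsilon h).$$
These exclude (ii), whatever the sign of $\beta$.

Put three sets into $E_t$.

- *Points lying in the enlarged gates of more than $S^{11C}$ distinct pairs (gate, enlarged gate) of good routes, for one of the four windows.* By conditions 2 and 3, the dilation factors are $O(S^{10C+1/10})$. By Claim 1, this set has measure $o(1)$.
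- *All other points lying in the bin pair and all four enlarged gates of a spoiled signature.* Each such point has $O(S^{44C})$ candidate signatures. So the expected measure is $O(S^{44C}\theta)=o(1)$.
- *All intervals in which $\mathcal S_s$ has density at least $1/128$, for one of the four centers $s$.* Their union has expected measure $O(1/K)$.

Taking the union over the $R\sigma$ choices of scale and sample gives $\mathbb E|E_t|=O(\varepsilon)$.

Suppose that the event of Claim 3 holds, and that (5) holds in $D$ for the classes of $P$ on these sampled strips. This has probability $1-O(\varepsilon)$. If the interval of $P_t$ is not contained in $E_t$, then the signature of $P$ is unspoiled and all its gates are valid. Applying (3) to every route of its class gives $\mathrm{low}_{\rm class}(D')\ge v_2'-v_1'-O(\varepsilon h)$. Hence, up to $O(\varepsilon h)$ at each step,
$$\Delta\psi'(P,I)\le v_2-v_1\le(v_2'-v_1')_+\le(X_{\rm class})_+\le c(P,I')\le c(P,I).$$
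So $I$ is certified. ∎

### 3.5 Choosing the last round

Let $\tau$ be the item used by $P$ at a random time, if there is one. Say that a round has a *jump* if $\tau$ is still unqueried at its end and the posterior probability that $P$ uses $\tau$ has more than doubled during it.

Let $Y_i$ be the value of $Y_\tau$ after round $i$, with $Y_i=0$ if there is no such item. Then $\mathbb EY_0\le\sum_\tau a_\tau=1$. By Bayes' rule, $Y_i$ is a supermartingale for the filtration generated by the time, $\tau$ and the transcript.

Thus $\zeta_i=(q+Y_i)/(q+Y_{i-1})$ has mean at most 1. A jump implies $\zeta_i\le2/3$. Consequently
$$\mathbb E[-\ln\zeta_i]\ge\mathbb E[\zeta_i-1-\ln\zeta_i]\ge\tfrac1{20}\Pr(\text{jump in round }i).$$
The left sides sum to at most $\ln(2/q)$. So one of the first $O(\log J)$ rounds has jump probability at most $\varepsilon$. This round depends only on the prior, and we stop after it. By (6), the total expected payment is at most $S^{-1/2}J^{-a}$ for large $b$.

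Given the final transcript, $P$ and $D'$ are independent. Consider the event that $P$ uses an unqueried item at time $t$, there is no jump, and the interval of $P_t$ lies in $E_t$. An item determines the vertex at time $t$. Summing over items shows that this event has probability at most $2\mathbb E|E_t|=O(\varepsilon)$.

The maximal certified strips are disjoint. On any unit interval outside them, $\Delta\psi'$ along $P$ is at most the cost of $P$ in $D'$. That cost exceeds the cost in $D$ by at most the duration of the unqueried items of $P$ there. Summing and using Claim 4, we get
$$\mathbb E\big(\mathrm{low}(D')-\mathrm{val}(D)\big)_+=O(\varepsilon)b.$$

Given the transcript, let $F_1(x)=\Pr(\mathrm{low}>x)$ and $F_2(x)=\Pr(\mathrm{val}<x)$. We have shown that $\mathbb E\int_0^bF_1F_2=O(\varepsilon)b$. Output a point $X$ at which the nonincreasing function $F_1$ crosses the nondecreasing function $F_2$. The left side of (2) is then $\mathbb E\int_0^b\min(F_1,F_2)$, which is $O(\sqrt\varepsilon)b$ by Cauchy–Schwarz. This proves (2), and hence Lemma 4. ∎

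## 4. Decomposing nearly shortest paths

From now on $b$ is a large power of two, and
$$J=\log b,\qquad\kappa=1/J,\qquad\gamma=(\log J)/J.$$
In Sections 4 and 5, the constants $C,C_1,C_2,\dots$ and those in $O(\cdot)$ do not depend on $b$. All other notation from Section 3 is released.

Consider a Monge system with $\ell$ steps and $N$ points, and measure time as a fraction of $\ell$. For a known potential $\Phi$, put $r(x,y)=d(x,y)+\Phi(x)-\Phi(y)$. Suppose we know a function $f$ such that, whenever $y$ is a time $s$ after $x$,
$$-\omega(s)\le r(x,y)\le f(x,y)\le r(x,y)+\omega(s)+\theta s^{2\kappa}r(x,y)_+,\qquad\omega(s)=\Lambda s^{1-\kappa},\tag{7}$$
where $\theta\le1$.

A *tube* $\tau$ is a subsystem on an interval of columns, with a single first point and a single last point. Let $s_\tau$ be its duration and $N_\tau$ its number of points. Its *charge* is its internal distance plus $\Phi(\text{start})-\Phi(\text{end})$. A *link* is any pair $(x,y)$, and its charge is $f(x,y)$. A *chain* is a concatenation of tubes and links.

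Let $M\ge J$, and let $L_0\ell$ be a power of two dividing $\ell$. Let $Y_i$ be the least power of two that is at least $ML_i^{-10\kappa}$, and put $L_{i+1}=L_i/Y_i^6$. The *level-$i$ blocks* are the aligned time intervals of length $L_i$.

**Lemma 5.** There is an absolute constant $C$ with the following property. If $N\le\ell^3$ and $\ell\ge(M/L_0)^C$, then one can compute from $f$, in $\mathrm{poly}(N)$ time, a family of tubes, arranged in levels, such that:

- (a) There are at most $(M/L_i)^C$ tubes of level $i$. Each lies in a level-$i$ block and has its ends at multiples of $L_{i+1}$.
- (b) $\sum_\tau s_\tau^{-2\gamma}Q(N_\tau,s_\tau\ell,\varepsilon)\le M^CL_0^{-C\gamma}Q(N,\ell,\varepsilon)$.
- (c) Any $x\in V_0$ and $y\in V_\ell$ with $r(x,y)\le\Lambda$ are joined by a chain that stops at every multiple of $L_0$ and has charge at most $r(x,y)+O(J(\theta+1/M)\Lambda)$.

Parts (a) and (b) hold even if (7) fails.

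*Proof.* Normalize $\Lambda=1$. Let $a_i=N(L_i/L_0)^7$, and use the levels $i$ with $a_i\ge1$. For these levels $L_i\ge L_0\ell^{-3/7}$, so $L_{i+1}\ell$ is a positive integer.

At level $i$, abbreviate
$$L=L_i,\quad Y=Y_i,\quad\lambda=\lambda_i=YL,\quad\mu=L/Y,\quad H=L/Y^4 .$$
For large $b$, we have $Y_{i+1}\le Y^2$, and $\omega(s)\le Ys$ whenever $s\ge L_{i+1}$. Hence $\omega(L)\le\lambda$. Also, $\omega(2H)$ and $\lambda_{i+1}$ are $o(\mu)$, and $\mu=o(\lambda)$, as $b\to\infty$.

We use two consequences of the Monge inequality and the bound $r\ge-\omega$. Here "small" means bounded above by $O(\nu)$, where $\nu$ is any upper bound on the relevant value of $\omega$.

- **Crossing.** If $x\le x'$ and $y\ge y'$, and $r(x,y)$ and $r(x',y')$ are small, then $r(x,y')$ and $r(x',y)$ are small.
- **Sandwiching.** If $z_1\le z\le z_2$, and $r(x,z_1)$, $r(x,z_2)$ and $r(x',z)$ are small for some $x'$ in the column of $x$, then $r(x,z)$ is small. This holds because $(x',z)$ crosses $(x,z_1)$ or $(x,z_2)$. The time-reversed statement also holds.

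**Hubs.** A *window* is an interval $[t-H,t+H]$ inside a level-$i$ block, with $t$ a multiple of $L_{i+1}$. A point of column $t$ is *live* if it has $f$-value at most $20\mu$ from some point of column $t-H$, and at most $20\mu$ to some point of column $t+H$.

Given a set $Z$, let each $z\in Z$ in the window send unit mass to the highest live point $h$ with $f(z,h)\le20\mu$, if there is one. If $z$ is later than $t$, use $f(h,z)$ instead. Let $\mathrm{hubs}(t,Z)$ consist of the points at which the cumulative mass reaches or passes a new positive multiple of $a_{i+1}$. There are at most $|Z|/a_{i+1}$ hubs, and every interval of mass at least $a_{i+1}$ contains one.

**Tubes.** Fix a level-$i$ block, and let $Z_0$ be its set of points. Call a point *through* if it has $f$-value at most $5\lambda$ from some point of the block's first column, and at most $5\lambda$ to some point of its last column.

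Take window centers $t,t'$ with $t'\ge t+2H$, and take $h\in\mathrm{hubs}(t,Z_0)$. For $v$ in column $t'+H$, let $Z(v)$ be the set of points $z$ at times in $[t,t'+H]$ such that
$$f(h,z)\le10\lambda\quad\text{and}\quad f(z,v')\le10\lambda\ \text{ for some through point }v'\ge v.$$
Choose the lowest $v$ with $|Z(v)|\le a_i$, if there is one. For each $h'\in\mathrm{hubs}(t',Z(v))$, create the tube from $h$ to $h'$ whose intermediate points are those of $Z(v)$. Also perform the time-reversed construction.

**Size.** Put $n_i=Y_i^6$, so that $a_i/a_{i+1}=n_i^7$. The block sizes sum to at most $2N$. So level $i$ has $O(n_i^{16}N/a_i)$ tubes, each with $O(a_i)$ points. This proves (a).

Since $s_\tau\ge L_i/n_i$, level $i$ contributes
$$O\big(n_i^{17}L_0^{-7\gamma}L_i^{2\gamma}\big)\,Q(N,\ell,\varepsilon)$$
to the sum in (b). Since $\gamma/\kappa=\log J$ is large, $n_i^{17}\le(2M)^{102}L_i^{-\gamma}$. Finally, $\sum_iL_i^\gamma=O(J)$. This proves (b).

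**Covering a path.** Let $P$ be a shortest path between the two given points. Consider a level-$i$ block, and now let $x,y$ denote the points of $P$ at its ends. The block is *cheap* if $r(x,y)\le\lambda_i$. Its *lens* is the set of its points $z$ with $r(x,z)+r(z,y)\le c\lambda_i$, where $c$ is an absolute constant fixed below.

A cheap block is *fat* if its lens has more than $a_i$ points, and *thin* otherwise. No level-0 block is fat. No block with $a_i<1$ is thin.

Fix a thin level-$i$ block, and call the level-$(i+1)$ blocks inside it *sub-blocks*. A window is *usable* if $P$ has $r$-value at most $\mu$ across it and each half of it contains a fat sub-block.

*Step 1: a usable window has a hub close to $P$.* Suppose that $Z$ contains the lenses of the two fat sub-blocks. We show that some $h\in\mathrm{hubs}(t,Z)$ satisfies
$$r(P_{t-H},h)\le O(\mu),\qquad r(h,P_{t+H})\le O(\mu).\tag{8}$$

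The point $P_t$ is live. Every $z$ in the left lens has $r(P_{t-H},z)\le5\mu$ and $r(z,P_t)\le5\mu$. So $z$ sends its mass to a point at or above $P_t$ that is reached from $P_{t-H}$ with $r$-value $O(\mu)$. Let $T^-$ be the highest of these points, and define $T^+$ symmetrically from the right lens.

The interval from $P_t$ to $\min(T^-,T^+)$ receives all the mass of one lens, so it contains a hub. This hub is live, and sandwiching in both time directions gives (8).

*Step 2: the block has a forward part and a backward part.* Call column $t$ *forward* if every through point $v\ge P_t$ with $r(x,v)\le30\lambda$ has $r(v,y)\le c'\lambda$. Define *backward* by time reversal. We claim that, for a large absolute constant $c'$ and any $t<\tilde t$, either $t$ is forward or $\tilde t$ is backward.

Otherwise, take violating points $v$ at time $t$ and $w$ at time $\tilde t$. Since $v$ is through, it has a continuation to the last column with $r$-value $O(\lambda)$. Let $v_1$ be the point of this continuation at time $\tilde t$.

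- If $v_1\le P_{\tilde t}$, then crossing with $P$ gives $r(v,y)\le O(\lambda)$.
- If $P_{\tilde t}\le v_1\le w$, then sandwiching gives $r(v_1,y)\le O(\lambda)$, and again $r(v,y)\le O(\lambda)$.

Hence $v_1>w$. Symmetrically, there is a point $w_1>v$ at time $t$ with $r(w_1,w)\le O(\lambda)$. The pairs $(v,v_1)$ and $(w_1,w)$ cross, so $r(v,w)\le O(\lambda)$. Then $r(v,y)\le O(\lambda)$, a contradiction.

So there is a time $t^*$ such that all earlier columns of the block are forward and all later ones are backward. Set $c=c'+23$.

*Step 3: one tube serves each part.* Let $t$ and $t'$ be the centers of the first and last usable windows lying strictly before $t^*$, and suppose that $t'\ge t+2H$. Choose $h\in\mathrm{hubs}(t,Z_0)$ satisfying (8). Then $r(x,h)\le3\lambda$.

If $z\in Z(P_{t'+H})$, with witness $v'$, then $r(x,z)\le13\lambda$ and $r(x,v')\le23\lambda$. Column $t'+H$ is forward, so $r(z,y)\le(10+c')\lambda$. Thus $Z(P_{t'+H})$ lies in the lens of the block, and has at most $a_i$ points. The set $Z$ chosen by the construction therefore contains it.

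In particular, $Z$ contains every $z$ with $r(h,z)\le4\lambda$ and $r(z,P_{t'+H})\le4\lambda$. These points include the two fat lenses near $t'$, so some $h'\in\mathrm{hubs}(t',Z)$ satisfies (8) at $t'$. They also include all points of the concatenated shortest paths $h\to P_{t+H}\to P_{t'-H}\to h'$.

Replace $P$ on $[t-H,t'+H]$ by a link to $h$, the tube from $h$ to $h'$, and a link back to $P$. This increases the charge by $O(\mu)$. Do the same, with time reversed, after $t^*$.

*Step 4: few fat sub-blocks remain.* At most $2Y^2$ disjoint windows have $r$-value above $\mu$ along $P$. This is because the block has $r$-value at most $YL$, and the gaps between the windows contribute at least $-YL$. So all such windows together cover length $O(Y^2H)$.

Let $t$ be the right end of a fat sub-block that was not replaced. One of the following holds:

- there is no fat sub-block in $[t,t+H]$, which happens $O(L/H)$ times;
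- $t$ is within $H$ of $t^*$ or of an end of the block;
- the window at $t$ has $r$-value above $\mu$;
- the window at $t$ is usable, but the usable centers on its side of $t^*$ span less than $2H$.

These sub-blocks therefore have total length $O(L/Y^2)$, and their values of $\omega$ sum to $O(\mu)$.

*Step 5: the chain.* Start with the level-0 blocks. Replace each block that is not thin by a single link. In each thin block, perform Step 3 and then treat the remaining sub-blocks recursively.

The thin blocks of level $i$, together with the $\omega$-terms of their remaining fat sub-blocks, contribute excess charge $O(1/Y_i)=O(L_i^\kappa/M)$.

Along $P$, the values $r_+$ of all level-$i$ blocks sum to at most $1+L_i^{-\kappa}\le2L_i^{-\kappa}$. So the $\theta$-terms of (7) contribute at most $2\theta L_i^\kappa$ at this level. Moreover, at most $2L_i^{-\kappa}/\lambda_i$ blocks are not cheap, and their $\omega$-terms contribute at most $2L_i^{-2\kappa}/Y_i\le2L_i^\kappa/M$.

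Since $\sum_iL_i^\kappa=O(J)$, part (c) follows. ∎

## 5. Proof of Theorem 3

Let $p=C_2\log J$, where $C_2$ is a large absolute constant. By induction on $\ell$, we construct an algorithm Est that never makes more than $\Gamma Q(N,\ell,\varepsilon)$ queries. We call this number the *budget* of the call. The constant $\Gamma$ depends only on $b$.

Reachability is known from $\tilde A$. So we may assume that the distance is finite, and delete points not reachable from the source. If $\varepsilon\ge1$, use $\tilde A$. If $Q\ge N$, or if $\ell$ is below a sufficiently large constant depending on $b$, query everything. This fits the budget for a suitable $\Gamma$. In the remaining case, $N\le\ell^3$.

Choose $j$ with $b^{j+1}\le\ell<b^{j+2}$. Append zero-cost singleton columns so that $\ell=b'b^j$, where $b\le b'\le b^2$. This changes $\ell$ and $N$ by a factor of at most $1+1/b$.

The whole system is the root *node*, of depth 0 and length $\ell_0=\ell$. For $1\le m\le j+1$, the nodes of depth $m$ are the aligned intervals of $\ell_m=b^{j+1-m}$ steps. Put
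$$\varepsilon_m=2^{m+1}\varepsilon,\qquad e_m=\varepsilon_m\ell_m,\qquad\theta_m=J^{-3m}.$$
Write $(\varphi\otimes F)(y)=\min_x(\varphi(x)+F(x,y))$.

A node of depth $m\ge1$ receives a function $\varphi$ on its first column. It returns a matrix $F$ between its end columns such that
$$d\le F\le d+e_m+\theta_m\,\mathrm{sl},\qquad \mathrm{sl}(x,y):=\varphi(x)+d(x,y)-(\varphi\otimes d)(y)\ge0.\tag{9}$$
In particular, $\varphi\otimes d\le\varphi\otimes F\le\varphi\otimes d+e_m$.

Every node first runs its children from left to right, with inputs $\varphi_0=\varphi$ and $\varphi_{t+1}=\varphi_t\otimes F_t$. The root does the same with input 0. For now, assume that all recursive estimates are correct.

### 5.1 The descendants supply (7)

Fix a node of depth $m\ge0$. We define $\Phi$ on its columns so that every proper descendant, with input $\varphi$ and error parameter $e$, has a constant $c$ with
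$$\Phi=\varphi+c\ \text{ on its first column},\qquad\Phi\le\varphi\otimes d+c+4e\ \text{ on its last column}.$$

On the boundaries of the node's children, set $\Phi=\varphi_t$. Next, consider a descendant that has the property, and let $e'=2e/b$ be the error parameter of its children. On its $t$-th internal boundary, set $\Phi=\varphi_t+c+3te'$, using its own sequence $\varphi_t$. Its children other than the last inherit the property by (9). The last child inherits it because $4e=2be'\le3(b-1)e'+4e'$.

Across each descendant, it follows that $0\le\mathrm{sl}\le r+4e$.

Let $f(x,y)$ be the cheapest concatenation of entries of descendants' matrices, plus $\Phi(x)-\Phi(y)$. Split a time interval of relative length $s$ into maximal proper descendants. Let $g\ge1$ be least such that nodes $g$ levels down have relative length at most $s$. Then $2^g=\Theta(s^{-\kappa})$.

All pieces are at least $g$ levels down. For $k\ge1$, those $g+k$ levels down have total relative length at most $2b^{1-k}s$. So the error parameters of the pieces sum to $O(e_ms^{1-\kappa})$. Their parameters $\theta$ are at most $\theta_{m+g}=O(\theta_{m+1}s^{2\kappa})$.

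Summing $r\ge-4e$ and (9) along a shortest path proves (7), with
$$\Lambda=C_1e_m,\qquad\theta=O(\theta_{m+1}).$$
We may take $C_1\ge2$. Inequality (7) then also holds for every larger $\Lambda$. Between the end columns of the node itself, $r\le\mathrm{sl}$.

### 5.2 Nodes other than the root

Let $M=1/\theta_{m+1}$. If $\varepsilon_m\ge1$, return the distances of $\tilde A$. Otherwise, let $N'$ be the number of points of the node. If $N'>\ell_m^3$ or $\ell_m<M^C$, query them all. In this case $N'\le M^CQ(N',\ell_m,\varepsilon_m)$.

In the remaining case, apply Lemma 5 with $L_0=1$ and $\Lambda=2C_1e_m/\theta_m$. Run Est on every tube with accuracy $\varepsilon_m/2$. Let $F$ be given by the cheapest estimated chains, with the potential removed.

To verify (9), first suppose that $\mathrm{sl}\ge\Lambda$. Then a single link has excess at most $C_1e_m+O(\theta_{m+1})\,\mathrm{sl}\le\theta_m\mathrm{sl}$. If instead $\mathrm{sl}<\Lambda$, then Lemma 5(c) gives excess $O(e_m/J^2)$, and the tube estimates add at most $e_m/2$.

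Every call on a tube of relative duration $s$, in a node of any depth $m\ge0$, is repeated $O(J(m+1)+\log(1/s))$ times, and the median is used. There are at most $b^{m+1}$ nodes of depth $m$. By Lemma 5(a) and a union bound, all the medians are correct with probability at least $0.99$. The number of repetitions is $O(J(m+1)s^{-\gamma})$.

The nodes of depth $m$ have at most $2N$ points in total, and $(\ell/\ell_m)^{3\gamma}\le J^{3(m+1)}$. By Lemma 5(b), the budgets and direct queries at depth $m\ge1$ total at most
$$J^{O(m)}2^{-pm}\,\Gamma Q.$$
For large $C_2$, the sum over all $m\ge1$ is at most $\Gamma Q/J$.

### 5.3 The root

Apply Lemma 5 with $L_0=1/b'$, $M=J^3$ and $\Lambda=C_1e_0=O(\varepsilon\ell)$. The source and sink have $r\le0$, so some chain between them has excess $O(\varepsilon\ell/J^2)$.

Compute a *coarse* estimate of every tube, with accuracy $2\varepsilon$. This uses budget $J^{O(1)}2^{-p}\Gamma Q\le\Gamma Q/J$, again for large $C_2$.

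A *fine* estimate has accuracy $\varepsilon/8$. Let $a_\tau$ be its budget, including repetitions. By Lemma 5(b), for an absolute constant $C_3\ge1$,
$$\sum_\tau s_\tau^{-\gamma}a_\tau\le J^{C_3}\Gamma Q.$$

Call a tube *short* if its level has $L_i<b^{-C_3-1}$, and *long* otherwise. Since $b^\gamma=J$, fine estimates of all the short tubes use budget at most $\Gamma Q/J$. Compute them.

There are only $b^{O(1)}$ long tubes. Let $L_*=L_{i+1}$, where $i$ is the last long level. Then $L_*\ge b^{-O(1)}$, and all long tubes have their ends at multiples of $L_*$. We use Lemma 4 to decide which of them to estimate finely.

**Columns and items.** Use the columns at multiples of $L_*$, with $L_0$ as the unit of time. The instance has length $b'$. Its items are the long tubes, with prices $a_\tau$.

Add $\omega(L_*)$ per step to all charges. The total added along any source–sink chain is $\Lambda L_*^{-\kappa}=O(\Lambda)$. The step costs $A=r+\omega(L_*)$ are nonnegative and Monge. Let $\psi$ be $r(\text{source},\cdot)$ plus the amount added so far.

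**Routes.** Call the source, the sink and the ends of long tubes *terminals*. For every pair of terminals, fix a cheapest estimated chain of links and short tubes that stops at the multiples of $L_0$ between them.

A route is a source–sink sequence of long tubes joined by these chains, whose estimated charge is at most $\Lambda$. Here we use coarse estimates for long tubes, and do not count the added amount. Let $k_j$ be its estimated charge in unit interval $j$, including the added amount. These numbers are nonnegative and total $O(\Lambda)$.

Cut each route at its terminals and at the multiples of $L_0$. For each piece, fix intermediate vertices, depending only on its endpoints, that minimize the sum of $f$ over its steps. By (7), for a piece from $x$ to $y$ with $k$ steps, this sum is at most $2(r(x,y)+k\omega(L_*))$.

Put $u=f+\omega(L_*)$ on each step, and add $k_j$ to $u$ on one step of unit interval $j$. Then $u$ totals $O(\Lambda)$ on every route. Only $b^{O(1)}$ vertices are used, and we discard the rest.

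**Gains.** Fix in advance the randomness of all fine estimates. The gain of a long tube with $\ell_\tau$ original steps is $(\text{coarse}-\text{fine})_+$, rounded down to a multiple of $\varepsilon\ell_\tau/8$. It lies in $[0,2\varepsilon\ell_\tau]$.

Subtracting the gain leaves an upper bound on the tube's true charge, with excess at most $\varepsilon\ell_\tau/4$. So the required inequality for $c_j$ holds. The chain from Lemma 5(c) yields a route, and therefore
$$\mathrm{low}=\psi(\text{sink}),\qquad\mathrm{low}\le\mathrm{val}\le\mathrm{low}+\varepsilon\ell/4+O(\varepsilon\ell/J^2).$$
The number low differs from the desired distance by a known amount.

**Applying the lemma.** Divide all costs by $C_4\varepsilon\ell/b'$, with $C_4$ a large absolute constant. Then $u$ totals at most $b'/4$ on each route, and gains are at most durations.

Round each $k_j$ up to a multiple of $1/b$, increasing $u$ correspondingly. Round $u$ up to multiples of half the step duration. Round prices up to multiples of their average. We obtain a screening instance of width $b^{O(1)}$. The rounding increases val by $O(\varepsilon\ell/b)$ in the original units, and at most doubles the total price.

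For fixed $b$, only finitely many rounded instances can arise, up to scaling of prices. Each has finitely many possible gain vectors. For each gain vector that occurs in some world, keep one such world whose value of low is within 1 of the supremum. A strategy for these finitely many worlds works for all worlds with those gains, with additional error at most 1 in the rescaled units. Thus the strategies of Lemma 4 form a finite table, which we build into the algorithm.

Use the lemma with $a=C_3+2$ and accuracy $1/(20C_4)$. Abort if the instance is malformed, or if the payment would exceed 100 times the lemma's bound. The budget spent is at most $\Gamma Q/J$ for large $b$.

With probability at least $1-0.01-0.1-0.01>2/3$, the output, converted to a distance, lies in $[d-\varepsilon\ell/10,\ d+\varepsilon\ell/2]$. Adding $\varepsilon\ell/10$ gives the required estimate, even allowing for the padding.

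All the parameters passed to Lemma 4 are absolute constants, so $b$ can be fixed last. The budgets and direct queries total at most $4\Gamma Q/J\le\Gamma Q$, which completes the induction.

**Running time.** A call does $\mathrm{poly}(N)$ work apart from its recursive calls. The recursion has depth $O(\log\ell)$. The values of $Q$ of a call's recursive calls sum to at most its own value. Every call with $\varepsilon<1$ has $Q\ge1$, and the top call recurses only if $Q<N$. So the total time is $\mathrm{poly}(N)$. ∎

## 6. Proof of Theorem 1

Enlarge the grid to a square whose side $n$ is a power of two. Give each new edge the cost of its coordinatewise projection onto the old grid, or 0 if the projection is a point. This preserves the optimum.

Let $\eta=\Theta(n^{-\alpha})$ be a power of two, let $\beta$ be a positive integer, and put
$$B=\eta^{-\beta},\qquad w=2n/B,\qquad\sigma=\eta^7w,\qquad R=\eta^{-6}.$$
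We will choose $\beta$ large and then $\alpha>0$ small. *Lattice lines* are the rows and columns at multiples of $\sigma$. They cut the grid into *bands* and *cells*.

**Canonical paths.** A *canonical rectangle* is a horizontal or vertical row of $k\ge R/2$ cells whose ends are at multiples of $z$ cells, for some power of two $z\in[\eta k/2,\,2\eta k]$. Each cell lies in $O(\eta^{-2}\log n)$ canonical rectangles.

In each of them, we find a corner-to-corner *canonical path* whose cost is within $O(\eta k\sigma)$ of optimal. Consider the horizontal case, and group the grid columns into groups of $\eta^{-5}$. Any path in the rectangle can be made to use no diagonals and to move vertically only at group boundaries, by changing $O(\sigma\eta^{-5})=O(\eta k\sigma)$ edges.

Estimate the cost of each row in each group to within $\eta^{-4}$, using $O(\eta^{-2}\log n)$ samples, and run dynamic programming on these estimates. Over all rectangles, this takes time $O(\eta^3n^2\log n)$ and succeeds with high probability.

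**The Monge system.** For $0\le t\le B$, let $V_t$ be the set of vertices with $i+j=tw$ that lie on a lattice line or on a canonical path. Then $N=O(B^2\eta^{-9}\log n)$.

Let $A$ be the grid distance divided by $w$. It is Monge because crossing grid paths share a vertex. Its finite entries lie in $[0,1]$, so we take $\tilde A=1$ on those entries. A query takes $O(w^2)$ time by dynamic programming.

**Claim 5.** Some path through all the sets $V_t$ has cost $\mathrm{OPT}+O(\eta n)$.

*Proof.* Let $P$ be an optimal path. For each horizontal band, consider the part of $P$ from its first vertex on the bottom line to its first vertex on the top line. Call this part *long* if its horizontal extent is at least $R\sigma$. From each end of the extent of a long part, trim at least $\sigma$ and at most an $O(\eta)$ fraction, so as to obtain a canonical rectangle. Do the same for vertical bands.

These rectangles form a chain: the upper right corner of each is coordinatewise at most the lower left corner of the next. This is clear for two rectangles of the same orientation. For a horizontal and a vertical one, the trimmed margins ensure that their projections on each axis have disjoint interiors, and the monotonicity of $P$ makes the two orders agree.

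Inside the rectangles, use the canonical paths. Between two consecutive rectangles, use the coordinatewise projection of $P$ onto the box spanned by their facing corners. Do likewise at the two ends of the grid.

Every edge of $P$ outside the long parts is retained. The new edges outside the rectangles lie on lattice lines and have total length $O(\eta n)$. Each canonical path costs at most $O(\eta k\sigma)$ more than the portion of $P$ in its rectangle. So the resulting path $P'$ has cost $\mathrm{OPT}+O(\eta n)$.

Suppose that $P'$ crosses the line $i+j=tw$ at a point outside $V_t$. This point is interior to a cell contained in one of the boxes. Neither band through that cell has a long part. So $P'$ has length $O(R\sigma)=O(\eta w)$ in the interiors of these two bands.

The upper left corner $v$ of the cell belongs to $V_t$. Replace each vertex before the crossing by its coordinatewise minimum with $v$, and each later vertex by its coordinatewise maximum with $v$, joining the two parts at $v$. This changes $O(\eta w)$ edges, all near the crossing. Doing so for every $t$ costs $O(\eta n)$ in total. ∎

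Apply Theorem 3 with accuracy $\eta$, and take the median of $O(\log n)$ runs. This estimates OPT to within $O(\eta n)$. The queries take time
$$O\big(w^2N(N/B^3)^\gamma\eta^{-p}\log n\big)=O\big(n^2B^{-\gamma}\eta^{-p-18}\log^3n\big),$$
which is $O(\eta n^2)$ for a large constant $\beta$. For small enough $\alpha$, the additional $\mathrm{poly}(N)$ time is $O(n)$.

To recover a path, build the sets $V_t$ again, with parameters $\eta_1=\Theta(n^{-\alpha/50})$ and $B_1=1/\eta_1$. They have $O(\eta_1^{-11}\log n)$ points in total. Estimate every finite distance between consecutive sets to within $O(\eta n)$, using the algorithm just described. Choose the cheapest estimated sequence, and solve its $B_1$ pieces exactly.

The error is $O(\eta_1n+B_1\eta n)=O(\eta_1n)$, and the time is $O(\eta_1n^2)$. This proves Theorem 1 with $\delta=\alpha/50$. ∎

## 7. Proof of Corollary 2

Let $k=n^{1-\delta/2}$.

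**(a)** Let $g>0$ be the gap penalty. Capping substitution costs at $2g$ does not change the optimum. So Theorem 1 gives additive error $O(gn^{1-\delta})$, which suffices when $\mathrm{OPT}\ge gk$. If $\mathrm{OPT}<gk$, an optimal path stays within $k$ diagonals of the main one, and banded dynamic programming finds it in $O(nk)$ time. Return the smaller of the two values.

**(b)** Hirschberg's algorithm [H] finds an LCS of length $L$ in $O(nL+n\log n)$ time. Run it for $O(nk)$ steps. If it does not finish, then $L\ge k$. The insertion–deletion distance is $m+n-2L$, so Theorem 1 gives a common subsequence of length $L-O(n^{1-\delta})$.

**(c)** Scale the metric so that the smallest nonzero distance is 1. Kuszmaul's algorithm [K] computes DTW exactly in time $O(n(1+\mathrm{OPT}))$. Run it for $O(nk)$ steps. If it does not finish, then $\mathrm{OPT}\ge k$. Give each grid edge the distance between the two points at its head. Theorem 1 then gives additive error $O(n^{1-\delta+\delta'})$, which suffices for $\delta'\le\delta/4$. The scale is known to within a factor of twice the spread from the distances to any one input point, and using that estimate only requires a smaller $\delta'$.

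**(d)** Let $\mathrm{dist}$ be the metric, and call the gap cost $g(x)$ the *mass* of the character $x$. The $(3+\varepsilon)$-approximation of [DKK] runs in time $\tilde O(n^{1.6})$ for fixed $\varepsilon$. It gives a number $D$ with $\mathrm{OPT}\le D\le4\,\mathrm{OPT}$. Assume that $D>0$, and put $\eta=n^{-\delta/20}$.

First consider two substrings, each of mass at most $D$. Their distance is their total mass minus the largest gain of a noncrossing matching. Here the pair $(x,y)$ gains
$$g(x)+g(y)-\mathrm{dist}(x,y)\in[0,\,2\min(g(x),g(y))].$$

We adapt the copying reduction for weighted LCS from [ABW]. Let $u=\eta^2D/n$. Replace each character $x$ by copies $x^1,\dots,x^{\lceil2g(x)/u\rceil}$. Allow $x^i$ to match $y^j$ exactly when $i=j$ and $iu$ is at most the gain of $(x,y)$.

A matching of gain $G$ yields at least $G/u-n$ matches of copies. Conversely, split a noncrossing matching of copies into maximal groups in which consecutive matches share an original character. The indices increase within a group. So the last match of a group has gain at least $u$ times the size of the group, and these last matches form a noncrossing matching of characters.

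Theorem 1, applied to a grid of side $O(n/\eta^2)$, therefore estimates the distance between the substrings to within $O(\eta^2D)$, in time $O(\eta^{-4}n^{2-\delta})$.

Now let $M_1(i)$ and $M_2(j)$ be the prefix masses of the two full strings. By the triangle inequality, $|M_1(i)-M_2(j)|\le D$ along an optimal path. Group the grid vertices into boxes according to $\lfloor M_1(i)/D\rfloor$ and $\lfloor M_2(j)/D\rfloor$. Only boxes whose two indices differ by at most 1 matter.

Among these, the boxes with a side shorter than $\eta n$ have total size $O(\eta n^2)$. Process them, and all edges between boxes, by exact dynamic programming.

There are $O(1/\eta)$ other boxes. In each, round every boundary index down to the first index of the box with the same value of $\lfloor M_1/(\eta^2D)\rfloor$, or of $\lfloor M_2/(\eta^2D)\rfloor$. Adding or removing a character changes an edit distance by at most its mass. So rounding changes each distance by $O(\eta^2D)$. Estimate the $O(\eta^{-4})$ rounded distances as above, and propagate values across the box in $O(n\eta^{-2})$ time using prefix minima.

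The total error is $O(\eta D)$, and the total time is $O(\eta n^2+\eta^{-9}n^{2-\delta})=O(\eta n^2)$. ∎
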